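# BPS polynomials at q = −1 are Welschinger invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Argüz and Bousseau conjectured that, on the blow-up of the plane at $n$ real points, BPS polynomials specialize at $q=-1$ to Welschinger invariants. They proved this for $n\le 6$. We prove it for all $n$. The proof extends the Finashin–Kharlamov combined count over all classes of a given canonical degree. We also show that BPS polynomials satisfy the dispersionless KP hierarchy and are determined by it together with Cremona invariance.

## 1. Introduction

Let $S_n$ be the blow-up of $\mathbb P^2$ at $n$ general real points. Write $\beta=dH-\sum a_iE_i=(d;a)$, and let $|\beta|=3d-\sum a_i$ be its *canonical degree*. Assume $m=|\beta|-1\ge0$.

Let $N_\beta$ be the genus zero Gromov–Witten invariant with $m$ point conditions. Let $W_\beta$ be the Welschinger invariant [W]. It counts real rational curves through $m$ real points, for a generic real almost complex structure, with sign $(-1)^{\#\text{solitary nodes}}$.

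The *BPS polynomial* of Argüz and Bousseau [AB] is
$$BPS_\beta(q)=\kappa^{1-m}\sum_{g\ge0}\hbar^{2g}\int_{[\overline M_{g,m}(S_n,\beta)]^{\rm vir}}(-1)^g\lambda_g\prod_{i=1}^m \mathrm{ev}_i^*(\mathrm{pt}),\qquad q=e^{i\hbar},\quad \kappa=\frac{\sin(\hbar/2)}{\hbar/2}.$$
It lies in $\mathbb Z[q+q^{-1}]$, encodes the Gopakumar–Vafa invariants of $S_n\times\mathbb P^1$, and satisfies $BPS_\beta(1)=N_\beta$. Our main result is Conjecture B of [AB].

**Theorem A.** *For every $n\ge 0$ and every $\beta\in H_2(S_n,\mathbb Z)$ with $|\beta|\ge1$,*
$$BPS_\beta(-1)=W_\beta .$$

**Previous results.** On toric del Pezzo surfaces, BPS polynomials are Block–Göttsche polynomials [BG, Bo1, AB], and the equality follows from Mikhalkin's correspondence theorem [Mi]. The best previous result known to me is the case $n\le6$ [AB, Theorem D], proved with floor diagrams relative to a conic. Argüz and Bousseau also prove a relative version for points on a conic. They remark that their method should extend to $n=7,8$, and that $n\ge9$ requires symplectic techniques. Ding and Hu [DH] extended these refined floor diagrams to higher genus, with applications to del Pezzo surfaces of degree at least 3.

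Theorem A is new for every $n\ge7$. Its proof does not use the cases $n\le 6$.

To state the second result, let $t=(t_1,t_2,\dots)$, $\partial_k=\partial/\partial t_k$, $[z]=(z^k/k)_{k\ge1}$ and $x^\beta=Q^d\prod z_i^{a_i}$. There is a unique series $\Omega(t)$ such that, for all $n$,
$$\Omega([z_1]+\dots+[z_n])=\sum_{|\beta|=1,\ d\ge1}BPS_\beta(q)\,x^\beta .$$
Put
$$[k]_q=\frac{\sin(k\hbar/2)}{\sin(\hbar/2)},\qquad D_q(z)=\sum_k[k]_qz^k\partial_k,\qquad \vartheta(z)=z^{-1}+D_q(z)\Omega .$$

**Theorem B.** *The series $\Omega$ satisfies*
$$\big(\vartheta(z)-\vartheta(w)\big)\,D_q(z)D_q(w)\Omega=-\partial_1\big(\vartheta(z)-\vartheta(w)\big).\tag{KP}$$
*Together with the elementary properties (A1)–(A3) of Section 2, this equation determines all BPS polynomials of all $S_n$.*

Equation (KP) is a form of the dispersionless KP hierarchy [TT]. Its first nontrivial coefficient gives the following Kontsevich-type relation. Let $\xi=q+2+q^{-1}$ and $B=BPS(q)$, and let $E,E'$ be two new exceptional classes. For $|\beta|\ge5$,
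$$B_\beta-(\xi+3)B_{\beta-2E}+4\xi B_{\beta-2E-2E'}-3(\xi-1)B_{\beta-3E}=\sum_{\beta_1+\beta_2=\beta}\binom{|\beta|-5}{|\beta_1|-2}B_{\beta_1}B_{\beta_2}.$$
For $\beta=3H$ this reads $B_{3H}-(\xi+3)=5$, that is, $B_{3H}=q+10+q^{-1}$.

**The idea.** Finashin and Kharlamov [FK1] add up the signed counts of all classes of a given canonical degree. They choose the signs so that terms exchanged by the reflection in a vanishing class cancel or combine.

We use the same sums with formal weights $x^\beta$, and impose their sign rule, or its opposite, along only one or two vanishing classes. On these "walls" the cancellations turn Solomon's open WDVV relations into three differential equations in $t$ (Section 5). The same three equations arise from (KP) at $q=-1$ (Sections 3 and 4). They have only one Cremona-invariant solution (Section 6).

Other ideas are borrowed as follows. Trading multiple points for tangencies comes from [GPS, Bo2, MS]. Extracting Hodge integrals from Virasoro constraints comes from [GeP]. The shape of (KP) is suggested by the relation between theta functions and two-point invariants in [GRZ].

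## 2. Combined counts

Call a function $I$ on the classes $(d;a)$ with $|\beta|\ge1$ (for all $n$) *admissible* if it has the following properties.

- **(A1)** $I$ is symmetric in the $a_i$. It is unchanged by appending an entry $0$, and by appending an entry $1$ when $|\beta|\ge2$.
- **(A2)** $I(E_i)=1$, and $I$ vanishes on every other class with $d\le0$ or with some $a_i<0$.
- **(A3)** $I$ is invariant under the Cremona transformation, which adds $d-a_1-a_2-a_3$ to each of $d,a_1,a_2,a_3$.

Properties (A1) and (A2) are standard for $N$ and $W$; see [GoP] and [CZ1, §5]. For $BPS$ we prove them in Section 3.1. Property (A3) holds for all three, because they are deformation invariants and a Cremona transformation centred at real points is a real isomorphism of blow-ups.

Give $t_k$ weight $k$. Power sums freely generate the ring of symmetric functions. So an admissible $I$ defines a unique series $\Omega^I=\sum_{d\ge1}Q^d\Omega^{(d)}(t)$, with $\Omega^{(d)}$ homogeneous of weight $3d-1$, such that for all $n$ and $m\ge 0$
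$$(\partial_1^m\Omega^I)([z_1]+\dots+[z_n])=\sum_{|\beta|=m+1,\ d\ge1}I(\beta)x^\beta .$$
The case $m=0$ is the definition, and the other cases follow from (A1).

Define operators $M_a$ by $\sum_aM_az^a=\exp\big(\sum_k z^k\partial_k/k\big)$. Taylor's formula gives
$$I(d;a)=M_{a_1}\cdots M_{a_n}\Omega^{(d)}\qquad\Big(\sum a_i=3d-1\Big).\tag{1}$$

**Notation.** In Sections 4 and 5, a numerical subscript $k$ on a function means $\partial_k$, and $u=\partial_1\Omega$. For a series $X=X(z)$ we write $X'=X(w)$ and $\Delta X=X-X'$. A prime never denotes a derivative.

## 3. Proof of (KP)

All invariants in this section are connected, carry the insertion $(-1)^g\lambda_g$, and are summed over $g$ with weight $\hbar^{2g}$.

### 3.1. Degeneration along a cubic

Let $\Gamma\subset\mathbb P^2$ be a smooth cubic. Consider the degree $d$ relative invariant of $(\mathbb P^2,\Gamma)$ with labelled contact points of orders $1,k_1,\dots,k_\ell$, where the first point is free and the others are fixed. Call it $R_d(k_1,\dots,k_\ell)$, and put
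$$\mathcal F(s)=\sum_{d\ge1}Q^d\sum_\ell\frac1{\ell!}\sum_{k_1+\dots+k_\ell=3d-1}R_d(k_1,\dots,k_\ell)\prod_i k_is_{k_i}.$$

Let $\mathcal G(T)$ be the positive-degree descendant potential of $\mathbb P^2$, with $T_j$ dual to $\sigma_j=j!\,\tau_{j-1}(\mathrm{pt})$ for $j\geq1$. Subscripts on $\mathcal F$ and $\mathcal G$ denote partial derivatives. We write $[y^k]$ for the coefficient of $y^k$.

**Proposition 1.**

(a) *$BPS$ is admissible, and $\Omega(t)=\kappa\,\mathcal F(s)$ with $s_k=(-1)^{k-1}t_k/(\kappa[k]_q)$.*

(b) *Define $s(T)$ and $L$ by*
$$L=y+\sum_{k\ge1}p_ky^{-k},\qquad p_k=\mathcal F_k(s),\qquad s_k=[y^k]\sum_jT_jL^j .$$
*Then $\mathcal G_j=\frac1{j+1}[y^0]L^{j+1}$.*

*Proof.* Degenerate $\mathbb P^2$ to the normal cone of $\Gamma$. Let the blown-up points and the point conditions specialize to general points in distinct fibres of the ruled component. Call the blown-up ruled component $Y$ and its fibre class $F$.

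Apply Li's degeneration formula [Li]. The class $\lambda_g$ vanishes on curves whose dual graph has a cycle, and it is multiplicative on trees. So we obtain a sum over bipartite trees, with a factor $k$ for each edge of contact order $k$.

A nonconstant map to $\Gamma$ gives a nowhere vanishing section of the Hodge bundle, which kills $\lambda_g$. Hence each $Y$-vertex maps to a single fibre, and its evaluation maps to $\Gamma$ all coincide. Its class is $kF-aE_i$ with $a\le k$. Let $\mu$ be its contact profile, of length $\ell$. Without interior markings, its virtual dimension after inserting $\lambda_g$ is $k-a+\ell-1$. There are three cases.

1. *$a\ne0$.* The fibre is fixed, so the vertex carries no point condition and no insertion of positive degree. Thus $k-a+\ell-1=0$. Either the vertex is the whole graph and has class $E_i$, or it is a maximally tangent $k$-fold cover of the $(-1)$-curve $F-E_i$. By [BP, Theorem 5.1] (see also [Bo2]), the latter contributes $\frac{(-1)^{k-1}}{k}\frac{\hbar}{2\sin(k\hbar/2)}$.

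2. *$a=0$, with no interior marking.* The insertions are pulled back from the curve $\Gamma$. So $k=\ell=1$, and the edge carries the point class on the $Y$ side. On a fixed smooth fibre, the trivial normal bundle contributes a second factor $\pm\lambda_g$. Since $\lambda_g^2=0$ for $g>0$, the contribution is $1$.

3. *$a=0$, with an interior marking $\sigma_j$.* The marking fixes the fibre. So it is the only marking, all edges carry the class $1$ on the $Y$ side, and again $g=0$. By the one-point formula for $(\mathbb P^1,\infty)$ [OP, Theorem 2], the contribution with labelled contact points is $j!/|\mu|!$ if $|\mu|+\ell=j+1$, and $0$ otherwise.

On the $\mathbb P^2$ side, edges of type 2 are free and all other edges are fixed. By dimension, each $\mathbb P^2$-vertex has exactly one free edge. These vertices are therefore counted by $\mathcal F$.

For (a), all markings are $\sigma_1$, so every $Y$-vertex is a leaf. Apart from the classes $E_i$, the invariants with $m$ points thus have generating function $\partial_{s_1}^m\mathcal F$, evaluated at
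$$s_k=\sum_iz_i^k\,\frac{(-1)^{k-1}\hbar}{2k\sin(k\hbar/2)} .$$
This gives the formula for $\Omega$, property (A1), and the vanishing in (A2). Finally, $BPS_{E_i}=BPS_H$ by (A1) and (A3), and $BPS_H=1$ by [AB, Theorem A].

For (b), the generating function of type 3 vertices is
$$V_j(p)=\sum_\ell\frac1{\ell!}\sum_{|\mu|+\ell=j+1}\frac{j!}{|\mu|!}\prod_i p_{\mu_i}=\frac{[y^0]L^{j+1}}{j+1}.$$
Cutting a tree at an edge gives $p_k=\mathcal F_k(s)$ and $s_k=\sum_jT_j\,\partial V_j/\partial p_k$. Rooting it at a marking gives $\mathcal G_j=V_j(p)$. ∎

### 3.2. A consequence of the Virasoro constraints

**Lemma 2.** *Put $\mathcal G_0=0$ and $\Sigma_i=i\,\mathcal G_{i-1}+\sum_{k\ge2}kT_k\mathcal G_{k-1,i}$. For $i,j\ge1$,*
$$\mathcal G_{i+1,j}-\mathcal G_{i,j+1}=\Sigma_i\,\mathcal G_{1,j}-\Sigma_j\,\mathcal G_{1,i}.\tag{2}$$

*Proof.* The Virasoro constraints hold for the toric Fano threefold $X=\mathbb P^2\times\mathbb P^1$ [Gi, Te]. In nonzero curve classes, the constraint $L_1$ (see [GeP] for the operator) states that for any product $J$ of insertions
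$$\big\langle(\tau_1(c_1)+\tau_0(c_1^2))J\big\rangle_g=\langle\mathsf R J\rangle_g-2\langle\tau_0(1)\tau_0(\mathrm{pt}_X)J\rangle_{g-1}-2\sum\langle\tau_0(1)J_1\rangle\langle\tau_0(\mathrm{pt}_X)J_2\rangle .$$
These brackets are the ordinary invariants of $X$. The sum runs over splittings of $J$, the genus and the class. The operator $\mathsf R$ is the derivation given, for $\gamma\in H^{2p}(X)$, by
$$\mathsf R\tau_a(\gamma)=(a+p-1)(a+p)\tau_{a+1}(\gamma)+(2a+2p-1)\tau_a(c_1\gamma)+\tau_{a-1}(c_1^2\gamma).$$

Take a class $(d,0)$ with $d>0$, and let $\omega$ be the point class of $\mathbb P^1$. All markings have the same image in $\mathbb P^1$. So a bracket with two factors $\omega$ vanishes. A bracket with one factor $\omega$, wherever it is placed, is the $\lambda_g$-invariant of $\mathbb P^2$.

Write $\tau_a=\tau_a(H^2)$ and take $J=\tau_a(H^2\omega)\,\tau_b\prod\tau_{e_i}$. In the split terms, $\tau_a(H^2\omega)$ must lie in $J_1$. Factors of degree zero vanish, because they contain $\mathrm{pt}_X$ and are unstable in genus zero, contain a second point class, or involve $\lambda_g^3=0$.

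Now subtract the same identity with $\omega$ moved from $\tau_a$ to $\tau_b$. After division by 2, the remaining terms are
$$(a+2)\langle\!\langle\tau_{a+1}\tau_b\rangle\!\rangle-(b+2)\langle\!\langle\tau_a\tau_{b+1}\rangle\!\rangle=\langle\!\langle\tau_0(1)\tau_a\rangle\!\rangle\langle\!\langle\tau_0\tau_b\rangle\!\rangle-\langle\!\langle\tau_0(1)\tau_b\rangle\!\rangle\langle\!\langle\tau_0\tau_a\rangle\!\rangle ,$$
where double brackets are generating functions in $T$ for $\mathbb P^2$. Put $i=a+1$ and $j=b+1$, multiply by $i!\,j!$, and apply the string equation. ∎

### 3.3. Change of variables

Work modulo a power of $Q$, with finitely many $T_j$ nonzero, so that all sums below are finite. Let $\mathsf a(y)=\sum_j jT_jL^{j-1}$. With indices $k,l\ge1$, define matrices and vectors
$$\mathsf H_{kl}=\mathcal F_{kl},\quad \mathsf L_{kl}=[y^{k-l}]L,\quad \mathsf A_{kl}=[y^{k+l}]\mathsf a,\quad \mathbf a_k=[y^k]\mathsf a,\quad(\mathbf m_j)_k=[y^k]L^j .$$
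The vectors $\mathbf m_j$ form a unitriangular basis, and $\mathbf e=\mathbf m_1$ is the first standard basis vector.

Differentiating Proposition 1(b) gives $\partial p/\partial T_j=\mathsf H(\mathbf m_j+\mathsf A\,\partial p/\partial T_j)$. Hence $\mathcal G_{ij}=\mathbf m_i^{\top}\mathsf K\mathbf m_j$, where $\mathsf K=(1-\mathsf{HA})^{-1}\mathsf H$. The matrix $\mathsf K$ is symmetric and satisfies
$$\mathsf K=\mathsf H(1+\mathsf{AK})=(1+\mathsf{KA})\mathsf H .$$

We have $\mathbf m_{i+1}=\mathsf L\mathbf m_i+([y^0]L^i)\,\mathbf e$ and $\Sigma_i=[y^0]L^i+\mathbf m_i^\top\mathsf K\mathbf a$. So (2) becomes
$$\mathsf L^\top\mathsf K-\mathsf{KL}=\mathsf K(\mathbf a\mathbf e^\top-\mathbf e\mathbf a^\top)\mathsf K .$$
Also $(\mathsf{LA})_{kl}=[y^{k+l}](L\mathsf a)-\delta_{k1}\mathbf a_l$, so $\mathsf{LA}-\mathsf{AL}^\top=\mathbf a\mathbf e^\top-\mathbf e\mathbf a^\top$. Therefore
$$0=(1+\mathsf{KA})\mathsf L^\top\mathsf K-\mathsf{KL}(1+\mathsf{AK})=(1+\mathsf{KA})(\mathsf L^\top\mathsf H-\mathsf{HL})(1+\mathsf{AK}).$$
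Thus $\mathsf L^\top\mathsf H=\mathsf{HL}$. This holds for all $s$, because $s(T)=T+O(Q)$ is invertible.

Let $\mathbf z=(z^k)_k$, $\mathbf w=(w^k)_k$ and $\theta(z)=L(1/z)$. Then $\mathsf L\mathbf z=\theta(z)\mathbf z-\mathbf e$, and so
$$(\theta(z)-\theta(w))\,\mathbf z^\top\mathsf H\mathbf w=-\partial_{s_1}(\theta(z)-\theta(w)).$$
By Proposition 1(a), $\vartheta(z)=-\theta(-z)$ and $\partial_1=\kappa^{-1}\partial_{s_1}$, while $D_q(-z)D_q(-w)\Omega=\kappa^{-1}\mathbf z^\top\mathsf H\mathbf w$. This proves (KP). ∎

## 4. Three equations at q = −1

Let $D(z)=\sum_kkz^k\partial_k$, and let $D^e(z)$ be its part with $k$ even. Let $D^o(z)=\sum_{k\text{ odd}}z^k\partial_k$, with no factor $k$. For any series $\Omega$ put
$$o=z^{-1}-D^o(z)\Omega,\qquad e=D^e(z)\Omega,\qquad h=o^2,$$
and consider the equations
$$D^o(w)(h+2u)=0,\tag{I}$$
$$2o_2+(oe)_1=0,\tag{II}$$
$$(\Delta h)^2D^e(z)D^e(w)\Omega+\Delta h\,\Delta(2e_2+ee_1)+\tfrac12\partial_1\big[(h+h')(\Delta e)^2\big]=0.\tag{III}$$

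**Proposition 3.** *The series of $BPS(-1)$ satisfies (I)–(III).*

*Proof.* The coefficients of (KP) are polynomials in $[2]_q$. Put $[2]_q=-2i\eta$, so that $q=-1$ corresponds to $\eta=0$. Let $\hat D(z)=-iD_q(iz)$. The coefficient of $z^k\partial_k$ in $\hat D$ is the coefficient of $z^k$ in $z/(1-2\eta z-z^2)$.

Splitting by parity in $z$, we may therefore write $\hat D=D^o+\eta D^e$ and $\hat\vartheta:=i\vartheta(iz)=o-\eta e$. Within this proof, $D^o,D^e,o,e$ and $h=o^2$ depend on $\eta^2$, and they take the values defined above at $\eta=0$. Equation (KP) becomes
$$\Delta\hat\vartheta\cdot\hat D(z)\hat D(w)\Omega=\partial_1\Delta\hat\vartheta.\tag{3}$$

Set $\eta=0$ in (3), and subtract the same equation with $w$ replaced by $-w$. This gives $o\,D^o(z)D^o(w)\Omega=-o'_1$, which is (I).

The coefficient of $w$ in (3) is $2\eta\hat\vartheta_2=\hat\vartheta\hat\vartheta_1+u_1$. Its odd part in $z$, divided by $\eta$, is (II). Its even part gives
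$$\Delta h_1=-2\eta^2\Delta(2e_2+ee_1).\tag{4}$$

Finally, divide (3) by $\Delta\hat\vartheta$ and sum over the four substitutions $(\pm z,\pm w)$. The result is $4\eta^2\,\Pi\, D^e(z)D^e(w)\Omega=\partial_1\Pi$, where
$$\Pi=\prod_{\pm,\pm}(\pm o\pm o'-\eta\Delta e)=(\Delta h)^2-2\eta^2(h+h')(\Delta e)^2+O(\eta^4).$$
Substitute (4), divide by $4\eta^2$ and set $\eta=0$. This gives (III). ∎

## 5. The Welschinger series satisfies the same equations

### 5.1. The WDVV relations as identities between combined counts

In this section $\Omega=\Omega^W$. Let $\Psi$ be $\frac18\Omega^N$ evaluated at $Q^2$ and $(2t_2,2t_4,2t_6,\dots)$. On a given $S_n$ we substitute $t=\sum[z_i]$ and also include the terms of the classes $E_i$. By convention, every $\partial_k$ annihilates these extra terms. Thus
$$\Omega=\sum_{|\beta|=1}W_\beta x^\beta,\quad u=\sum_{|\beta|=2}W_\beta x^\beta,\quad\Psi=\frac18\sum_{|\beta|=1}N_\beta x^{2\beta},\quad\Psi_2=\frac14\sum_{|\beta|=2}N_\beta x^{2\beta}.$$

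A divisor class $A$ acts by $\partial_Ax^\beta=(A\cdot\beta)x^\beta$. We write this as a subscript, applied after any numerical subscripts. Define a bilinear pairing by $\langle x^{\beta_1},x^{\beta_2}\rangle=(\beta_1\cdot\beta_2)x^{\beta_1+\beta_2}$. For $c=-K_{S_n}$ we have
$$\Omega_c=\Omega,\quad u_c=2u,\quad\Omega_{2c}=3\Omega_2,\quad\Psi_c=2\Psi,\quad\Psi_{2c}=4\Psi_2 .$$

Let $W_{\beta,l}$ be the Welschinger invariant with $l$ conjugate pairs of points. Welschinger's formula [W, Theorem 3.2; Br] states that $W_{\beta,1}=W_\beta-2W_{\beta-2E}$ for a new exceptional class $E$. Since $M_1^2-2M_2=-\partial_2$, the sums of $W_{\beta,1}x^\beta$ in canonical degrees 3 and 4 are $-\Omega_2$ and $-u_2$.

We use three known relations, valid for all divisor classes.

- **(C)** $\langle\Psi_{AB},\Psi_{CF}\rangle+(A\cdot B)\Psi_{2CF}+(C\cdot F)\Psi_{2AB}$ is symmetric in $A,B,C,F$.
- **(R1)** $\mathcal T(A,B,C):=\langle\Psi_{AB},\Omega_C\rangle+(A\cdot B)\Omega_{2C}-\Omega_{AB}u_C$ is symmetric in $A,B,C$.
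- **(R2)** $\langle\Psi_{AB},u\rangle+(A\cdot B)u_2-\Omega_{AB}u_1+u_Au_B=\Psi_{2AB}$.

Relation (C) is the WDVV equation with four divisors, in canonical degree 2.

Relations (R1) and (R2) are Solomon's open WDVV relations (see [HS]), proved by Chen for all compact real symplectic fourfolds. They are the third and first relations of [C, Theorem 1.1] with $l=1$, in canonical degrees 3 and 4 respectively. Chen normalizes $A\cdot B=1$ and $A\cdot C=0$. The general case follows by multilinearity, since $\mathcal T(A,B,C)-\mathcal T(A,C,B)$ is unchanged when a multiple of $B$ is added to $C$.

Chen uses $\mathrm{Pin}^-$ signs. By the sign comparison of [CZ2], her invariants on $S_n$ are $(-1)^{l+1}\chi(\beta)W_{\beta,l}$ for a character $\chi$ with values $\pm1$. In both relations, passing to Welschinger's signs therefore changes only the sign of the products of a complex and a real invariant. Relation (R2) appears with Welschinger's signs in [CZ1, Theorem 1].

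### 5.2. The wall $z_2=-z_1$

Let $\alpha=E_1-E_2$ and
$$f=z^{-2}+2D(z)\Psi .$$
The series $f$ is even in $z$ and depends only on $Q$, $z$ and $t_2,t_4,\dots$.

Each $Q$-coefficient of the identities we seek involves finitely many $t_k$. So it suffices to prove them after substituting $t=\sum[z_i]$, with a few $z_i$ specialized and arbitrarily many left free.

**Proposition 4.** *We have $o^2+2u=f$. In particular, (I) holds.*

*Proof.* Restrict to $z_1=z$, $z_2=-z$. The series $\Psi$ is symmetric in $z_1^2,z_2^2$. Hence $\Psi_\alpha$ vanishes on this wall, together with its derivatives along $\alpha^\perp$. Direct differentiation gives $\Psi_{\alpha\alpha}=f$ and $\Omega_\alpha=-2o$.

The relation $\mathcal T(\alpha,c,H)=\mathcal T(\alpha,H,c)$ now reads
$$-f\,\Omega_{\alpha H}-\Omega_\alpha u_H=-\tfrac12f_H\Omega_\alpha-2u\,\Omega_{\alpha H}.$$
Since $\partial_H=Q\partial_Q$, this says that $o^2/(f-2u)$ is independent of $Q$. At $Q=0$ it equals 1. ∎

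From now on, $h=o^2=f-2u$.

*Remark.* On $S_8$, take $x^\beta=i^{\hat q(\beta)+\beta^2}$, where $\hat q$ is the quadratic function of [FK1] and $\alpha$ is a vanishing class. This point lies on the wall. The lines $-K\pm\rho$, for $\rho$ a root of $E_8$, cancel in $o$. Also $f=\frac12\sum_\rho(\alpha\cdot\rho)^2=60$. So $u=30$, which is the count of [FK1]. When $o=0$, identities of the form $2u=f$ are known from the sequels [FK2, FK3].

### 5.3. The wall $z_1=z_2$, $z_3=z_4$

**Proposition 5.** *The series $\Omega^W$ satisfies (II) and (III).*

*Proof.* Let $\gamma=E_3-E_4$, and restrict to $z_1=z_2=z$, $z_3=z_4=w$. All our combined counts are invariant under the reflections in $\alpha$ and $\gamma$. So derivatives of odd order in $\alpha$ or in $\gamma$ vanish on this wall.

On functions of $t$, the operator $\partial_\alpha^2$ restricts to $2D(z)$. Put
$$v=z^{-1}+D(z)\Omega,\qquad G=D(z)D(w)\Omega,\qquad P=D(z)D(w)\Psi .$$
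On the wall,
$$\Omega_{\alpha\alpha}=2v,\quad u_{\alpha\alpha}=2v_1,\quad\Omega_{2\alpha\alpha}=2v_2,\quad\Psi_{\alpha\alpha}=f,\quad\Psi_{2\alpha\alpha}=f_2 .$$
The same formulas hold for $\gamma$ with primes. Also $\Omega_{\alpha\alpha\gamma\gamma}=4G$ and $\Psi_{\alpha\alpha\gamma\gamma}=4P$.

Let $V=\{\alpha,\gamma\}^\perp$; it contains $c$. Write
$$\langle X,Y\rangle=(X,Y)-\tfrac12X_\alpha Y_\alpha-\tfrac12X_\gamma Y_\gamma ,$$
where $(X,Y)$ is the contribution of $V$. It involves only derivatives tangent to the wall.

*Step 1: identities for one root.* Let $A\in V$. The relation $\mathcal T(\alpha,\alpha,A)=\mathcal T(\alpha,A,\alpha)$ gives
$$(f,\Omega_A)=2\Omega_{2A}-vh_A,\qquad\text{and so}\qquad(f,\Omega)=6\Omega_2-2hv.\tag{5}$$

Differentiating $\mathcal T(A,c,\alpha)=\mathcal T(\alpha,c,A)$ along $\alpha$ gives
$$2(\Psi_A,v)-f_Av+(A\cdot c)v_2-\Omega_Av_1=(f,\Omega_A)-fv_A-vu_A .$$
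By (5), this becomes
$$2(\Psi_A,v)=2\Omega_{2A}+\Omega_Av_1+vu_A-fv_A-(A\cdot c)v_2.\tag{6}$$

Relation (C) for the orderings $(A,c,\alpha,\alpha)$ and $(A,\alpha,c,\alpha)$ gives
$$2(\Psi_A,f)=8\Psi_{2A}-(A\cdot c)f_2-ff_A.\tag{7}$$

Relation (R2) for $(\alpha,\alpha)$ gives
$$(f,u)=f_2+2u_2+2u_1v.\tag{8}$$

Differentiating (R2) for $(\alpha,c)$ along $\alpha$ gives $(f,u)-hv_1-u_1v=2f_2$. With (8), this is
$$hv_1-u_1v+h_2=0.\tag{9}$$

Identities (5)–(9) also hold with primes.

Write $v=e+r$, with $r$ odd in $z$. Since $h=o^2$ and $oo_1=-u_1$, the even part of (9) is $o\,[(oe)_1+2o_2]=0$. This proves (II). The odd part is $hr_1=u_1r$, which gives
$$\partial_1(hr^2)=0.\tag{10}$$

*Step 2: eliminating the intersection form.* Let $\nabla X$ be the $V$-valued series defined by $Y_{\nabla X}=(X,Y)$. Then $c\cdot\nabla f=2f$ and $c\cdot\nabla v=v$. Identities (6) and (7) are linear in $A$, so we may substitute gradients for $A$.

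Put $A=\nabla f$ in the primed version of (6), and $A=\nabla v'$ in (7). The left sides agree, because the Hessian of $\Psi$ is symmetric. Equating the right sides and using (5) and (8), we get
$$(f-f')\,(f,v')=2\big[fv'_2+hv\,v'_1-f_2v'-u_1vv'\big]+U(z)+U^*(w),$$
where $U=-2(f,\Omega_2)$ and $U^*=8(\Psi_2,v)-6\Omega_2v_1-2u_2v$.

The same derivation applies with $(z,w)$ replaced by $(w,z)$, $(z,z)$ or $(w,w)$. Add the versions $(z,w)$ and $(w,z)$, and subtract the other two. The terms $U$ and $U^*$ cancel, and each product $XY'$ becomes $-\Delta X\,\Delta Y$. Hence
$$\Delta f\,\big[(f,v')-(f',v)\big]=-2\big[\Delta f\,\Delta v_2+\Delta(hv)\,\Delta v_1-\Delta f_2\,\Delta v-u_1(\Delta v)^2\big].\tag{11}$$

*Step 3: the identity for two roots.* On the wall,
$$\partial_\alpha\partial_\gamma\mathcal T(\alpha,c,\gamma)=4\big[(f,v')-fG-2Pv'-vv'_1\big].$$
By (R1), this is symmetric in $z$ and $w$. Therefore
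$$\Delta f\cdot G=(f,v')-(f',v)+2P\,\Delta v+v'v_1-vv'_1.\tag{12}$$

Equation (KP) at $q=1$, written in terms of $\Psi$, says that $\Delta f\cdot P=-\Delta f_2$. Multiply (12) by $\Delta f=\Delta h$ and substitute (11). The terms containing $\Delta f_2$ cancel. Using $2\Delta(hv)=(h+h')\Delta v+(v+v')\Delta h$ and $h_1=-2u_1$, we obtain
$$(\Delta h)^2G+\Delta h\,\Delta(2v_2+vv_1)+\tfrac12\partial_1\big[(h+h')(\Delta v)^2\big]=0 .$$

Take the part that is even in both $z$ and $w$. It is the left side of (III) plus
$$\tfrac12\partial_1\big[(h-h')(r^2-r'^2)+(h+h')(r^2+r'^2)\big]=\partial_1(hr^2+h'r'^2).$$
This vanishes by (10), which proves (III). ∎

## 6. Uniqueness

The following lemma rests on the normality of the Padé table of the logarithm.

**Lemma 6.** *Let $\mathcal B$ be a commutative graded $\mathbb Q$-algebra generated by elements $P_j$ of degree $j\ge1$, with $P_{i+1}P_j=P_iP_{j+1}$. Define $b_k$ by*
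$$\sum_k b_k\tau^k=\exp\Big(\sum_j P_j\tau^j/j^2\Big).$$
*Let $m\ge0$. If $b_k=0$ for all $k>m$, then $\mathcal B_n=0$ for all $n\ge2m+2$.*

*Proof.* A monomial of degree $n$ in the $P_j$ depends only on its number $r$ of factors. Let $\lambda$ be a linear form on $\mathcal B_n$, with value $\lambda_r$ on these monomials. Put $\phi(x)=\sum_{r=1}^n\lambda_rx^r/r!$ and $\Lambda=\sum_j\tau^j/j^2$. With dots denoting derivatives,
$$\lambda(b_kP_{n-k})=[\tau^k]\,\dot\phi(\Lambda)\quad(k\le n-1),\qquad\lambda(b_kP_1P_{n-k-1})=[\tau^k]\,\ddot\phi(\Lambda)\quad(k\le n-2).$$
So $\dot\phi(\Lambda)=A+O(\tau^n)$ and $\ddot\phi(\Lambda)=B+O(\tau^{n-1})$, where $A$ and $B=\sum B_i\tau^i$ are polynomials of degree at most $m$.

Applying $\tau\,d/d\tau$ to the first equation gives $\tau\dot A+B\log(1-\tau)=O(\tau^n)$. Thus
$$\sum_{i=0}^m\frac{B_i}{k-i}=0\qquad(m+1\le k\le2m+1).$$
This Cauchy matrix is invertible, so $B=0$. Since $\deg\ddot\phi\le n-2$, it follows that $\ddot\phi=0$. Finally, $0=\lambda(b_n)=\lambda_1/n^2$. Hence $\lambda=0$. ∎

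**Proposition 7.** *At most one admissible $\mathbb Q$-valued function has a series satisfying (I)–(III).*

*Proof.* By (A1)–(A3), two such functions agree for $d\le1$. Let $d\ge2$, and suppose they agree in all degrees below $d$. Let $\delta$ be the difference of their polynomials $\Omega^{(d)}$, and put $\nu=3d-1$. Let
$$\mathcal A=\mathbb Q[\partial_1,\partial_2,\dots]/\operatorname{Ann}(\delta),\qquad\deg\partial_k=k .$$
It suffices to show that $\mathcal A_\nu=0$.

Subtract the $Q^d$-coefficients of (I)–(III) for the two functions. All nonlinear terms cancel by induction. With $P_j=j\partial_{2j}$, we obtain these relations in $\mathcal A$:

- (i) $\partial_j\partial_k=0$ for odd $j\ge1$ and odd $k\ge3$;
- (ii) $2\partial_2\partial_k=(k+1)\partial_1\partial_{k+1}$ for odd $k$;
- (iii) $P_{i+1}P_j=P_iP_{j+1}$ for $i,j\geq 1$.

A class with $a_1+a_2+a_3>d$ is Cremona equivalent to a class of smaller degree. The $M_a$ generate $\mathbb Q[\partial_1,\partial_2,\dots]$, so (1) gives a fourth relation:

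- (iv) $M_aM_bM_c=0$ whenever $a,b,c\ge0$ and $a+b+c>d$.

Let $\mathcal B\subset\mathcal A$ be the subalgebra generated by the $P_j$. The elements $b_k$ of Lemma 6 are
$$b_k=\sum_{a+b=2k}(-1)^aM_aM_b .$$

*Step 1: $(M_i\mathcal B)_\nu=0$ for all $i\ge0$.* This is clear if $\nu-i$ is odd or if $i>d$. Otherwise $d-i=2m+1$ with $m\ge0$, and (iv) gives $M_ib_k=0$ for $k>m$. Apply Lemma 6 to $\mathcal B/\operatorname{Ann}(M_i)$ with $n=(\nu-i)/2$. Its hypothesis holds because $n-(2m+2)=(d+i-3)/2$, and $d+i$ is odd and at least 2.

*Step 2: $(\partial_2\mathcal A)_\nu=0$.* By (i), $\mathcal J=\sum_{k\ge3\text{ odd}}\partial_k\mathcal B$ is an ideal. Modulo $\mathcal J$, the element $i!\,M_i$ is a monic polynomial of degree $i$ in $\partial_1$ over $\mathcal B$. Hence $\mathcal A=\sum_iM_i\mathcal B+\mathcal J$. By (ii), $\partial_2\mathcal J\subset M_1\mathcal B$. Now apply Step 1.

*Step 3.* By Step 2, we may compute $\mathcal A_\nu$ modulo $\partial_2$. There, (i)–(iii) give $\partial_1\partial_k=0$ for $k\ge2$, and $\partial_j\partial_k=0$ for $j,k\ge2$ of the same parity. So every monomial in the $\partial_k$ with at least three factors vanishes, unless it is a power of $\partial_1$. Moreover, $\partial_1^\nu=(\nu-1)!\,M_1M_{\nu-1}=0$ by (iv).

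It follows that every product of degree $\nu$ of three or more $M_a$ with $a\ge1$ vanishes. Such products with one or two factors vanish by (iv). These products span $\mathcal A_\nu$, so $\mathcal A_\nu=0$. ∎

**Proof of Theorem A.** The functions $BPS(-1)$ and $W$ are admissible. Their series satisfy (I)–(III) by Propositions 3, 4 and 5. By Proposition 7 they are equal. ∎

**End of the proof of Theorem B.** Take two admissible solutions of (KP) over $\mathbb Q(q^{1/2})$ that agree in degrees below $d$. Their difference $\delta$ in degree $d$ is annihilated by the operators in (iv) and by
$$[i+1]_q[j]_q\,\partial_{i+1}\partial_j-[i]_q[j+1]_q\,\partial_i\partial_{j+1}.$$
This is a finite linear system for $\delta$, with coefficients polynomial in $[2]_q$. It suffices to show that it has full rank at $q=1$.

At $q=1$, put $P_j=j\partial_j$, so that $b_k=M_k$. By (iv), $M_k\delta=0$ for $k>d$. Also $M_d\delta=0$, because it has positive weight and is annihilated by every $M_a$ with $a\ge1$. Lemma 6, with $m=d-1$ and $n=3d-1\ge2d$, gives $\delta=0$. ∎
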